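\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\Str}{{\mathbb S}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mV}{\mathcal{V}}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\bnu}{\boldsymbol{\nu}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defi}[theorem]{Definition}
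\numberwithin{equation}{section}

\title[Non-Stationary Random Schr\"odinger Operators on Strips]{Localization for Non-Stationary Random Schr\"odinger Operators on Strips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Schr\"odinger operators on a strip whose potential values are independent, uniformly bounded, and have variances bounded from below. Neither identical distribution nor any regularity is required. We prove spectral localization and exponential dynamical localization at all energies. In particular, Bernoulli noise of any amplitude localizes every bounded potential on every strip. Freezing part of the randomness extends localization to finite range Gibbs fields and to generic block factors. The main step is a non-stationary version of the Goldsheid--Margulis theorem on gaps in the Lyapunov spectrum.
\end{abstract}

\maketitle

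\section{Introduction}

Strips are the simplest setting in which Anderson localization is not governed by a single Lyapunov exponent. Fix a width $W\in\N$, let $\Str=\Z\times\{1,\dots,W\}$, and consider on $\ell^2(\Str)$ the operator
\begin{equation}\label{e.model}
[H\psi](x)=\sum_{y\in\Str,\ |y-x|=1}\psi(y)+v(x)\psi(x)
\end{equation}
with a random potential $v$. One asks for spectral localization, that is, pure point spectrum with exponentially decaying eigenfunctions. One also asks for dynamical localization, that is, off-diagonal decay of $e^{-itH}$ that is uniform in $t$.

For i.i.d.\ potentials both are well understood. On the line, regular distributions were treated by Kunz and Souillard \cite{KS}, and arbitrary ones by Carmona, Klein and Martinelli \cite{CKM}. On strips, Goldsheid and Margulis \cite{GM} proved that no Lyapunov exponent vanishes. Klein, Lacroix and Speis \cite{KLS} then obtained localization for singular distributions, including Bernoulli ones, and Macera and Sodin \cite{MS} gave a single-scale proof with sharp decay rates.

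Much less is known when the values of the potential are singular and not identically distributed. The basic example is a deterministic potential plus Bernoulli noise. For $W=1$ localization was established by Gorodetski and Kleptsyn \cite{GK2}; see also \cite{SVW}. In dimensions two and three, Hurtado \cite{H1,H2} proved it near the bottom of the spectrum. The argument of \cite{GK2} rests on a non-stationary Furstenberg theorem \cite{GK1} (see also \cite{Go}), which controls the norm of a random product. On a strip one has to control the $W$-th singular value of a product of $2W\times 2W$ matrices. The stationary theory \cite{GR,GM} does this through the semigroup generated by the support of the distribution, and there is no such semigroup when the distribution changes at every step. To the best of our knowledge, the problem has been open for every $W\ge2$.

Non-stationary results also matter for stationary models. Damanik, Gorodetski and Kleptsyn \cite{DGK} proved localization on the line for all non-constant bounded block factors of i.i.d.\ sequences. They freeze some of the underlying variables, which leaves independent but differently distributed transfer matrices, and they observe that the degeneracy to be excluded is an algebraic condition.

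Our first result solves the non-stationary problem on all strips:

\begin{theorem}\label{t.main}
Let $v(x)$, $x\in\Str$, be independent real random variables. Assume that for some $M,\varepsilon>0$ we have $|v(x)|\le M$ and $\operatorname{Var}v(x)\ge\varepsilon$ for all $x$. Then, almost surely, the operator \eqref{e.model} has pure point spectrum and all its eigenfunctions decay exponentially.
\end{theorem}

There are no exceptional energies, and dynamical localization holds in expectation:

\begin{theorem}\label{t.dynloc}
Under the assumptions of Theorem~\ref{t.main}, there are $C,c>0$, depending only on $W$, $M$ and $\varepsilon$, such that for all $x,y\in\Str$,
\begin{equation}\label{e.dl}
\E\sup_{|f|\le1}|\langle\delta_x,f(H)\delta_y\rangle|\le Ce^{-c|x-y|}.
\end{equation}
The supremum is over Borel functions, so it includes $f(H)=e^{-itH}$.
\end{theorem}

As in \cite{DGK}, freezing carries these statements over to correlated potentials:

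\begin{theorem}\label{t.corr}
Let $\mA$ be a finite set with at least two elements.
\begin{enumerate}[{\rm(a)}]
\item Let $\mA\subset\R$, and let $v\in\mA^{\Str}$ be a Gibbs field for a uniformly bounded interaction of finite range, which need not be translation invariant. Then the conclusion of Theorem~\ref{t.main} holds, and so does \eqref{e.dl} with some $C,c>0$.
\item Let $\{\xi_n\}$ be i.i.d.\ with full support in $\mA$, let $r\in\N$, and let
$$
(v(n,1),\dots,v(n,W))=\phi(\xi_n,\dots,\xi_{n+r-1}),\qquad \phi:\mA^r\to\R^W.
$$
For all $\phi$ outside a proper algebraic subset of the vector space of such maps, the conclusion of Theorem~\ref{t.main} holds. Moreover, there is a finite set $\mathcal E\subset\R$ such that for each compact interval $I\subset\R\setminus\mathcal E$, the bound \eqref{e.dl} holds for $f(H)\chi_I(H)$, with constants depending on $I$.
\end{enumerate}
\end{theorem}

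Let us outline the proof. We take from \cite{DGK} the idea that a degeneracy of the transfer matrices is algebraic, so that it can be refuted at parameter values far from those of the model. There the parameter is the energy. Here it is the value of the potential itself. At first sight this cannot work, because a Bernoulli variable takes only two values. However, the linear spans attached to longer and longer products have non-decreasing dimensions. When the dimension stops growing, the span is invariant under a whole algebraic group (Lemma~\ref{l.span}). From that moment the potential may be given arbitrary, even complex, values, and the degeneracy is ruled out by a positivity argument (Lemma~\ref{l.two}). This leads to Theorem~\ref{t.GM}, which says that every Lagrangian plane is expanded exponentially with high probability. A Wegner estimate and the decay of the Green function both follow from that one statement. Freezing and Fubini's theorem then give Theorem~\ref{t.corr}.

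\begin{remark}
\
\begin{enumerate}[a)]
\item Lemma~\ref{l.two} and Proposition~\ref{p.loc} are proved for block Jacobi operators. Theorems~\ref{t.main} and~\ref{t.dynloc} therefore also hold on $\Z$ for any bounded real symmetric hopping $t(x,y)$ of range $W$ with $\inf_x|t(x,x+W)|>0$. To see this, group the sites into intervals of length $W$.
\item No irreducibility is needed. For instance, Lemma~\ref{l.two} applies when the noise is constant on each cross-section, so that there is a single Bernoulli variable for every $n\in\Z$.
\item The constants come from compactness arguments and are not effective. We do not treat unbounded potentials.
\item For $W=1$, the result of \cite{DGK} is stronger than Theorem~\ref{t.corr}(b), since it covers all non-constant codes. On strips some non-constant codes have to be excluded, see Section~\ref{s.ex}. We do not classify them.
\end{enumerate}
\end{remark}

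\section{Non-Stationary Goldsheid--Margulis Theorem}\label{s.GM}

We treat two cases together. Either $G=\SL(d,\R)$, $1\le k<d$, and $\mF$ is the set of $k$-planes in $\R^d$; or $G=\Sp(2W,\R)$, $d=2W$, $k=W$, and $\mF$ is the set of Lagrangian planes. We represent $P\in\mF$ by a unit vector of $\mV=\bigwedge^k\R^d$, defined up to sign. Thus $\langle P,Q\rangle\ne0$ if and only if $Q\cap P^\perp=\{0\}$. The singular values of $g\in G$ are denoted by $\sigma_1(g)\ge\dots\ge\sigma_d(g)$.

For a probability measure $\mu$ on $G$, let $\Gamma_\mu$ be the smallest real algebraic subgroup of $G$ that contains
$$
\{g^{-1}g' : g,g'\in\supp\mu\}.
$$
Let $\Gamma^0_\mu$ be its identity component in the Zariski topology. We use two conditions:
\begin{itemize}
\item[(B1)] \textbf{Transversality}: for all $P,Q\in\mF$ there is $\gamma\in\Gamma_\mu^0$ with $\langle P,\gamma Q\rangle\ne0$.
\item[(B2)] \textbf{Contraction}: the ratio $\sigma_k/\sigma_{k+1}$ is unbounded on $\Gamma^0_\mu$.
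\end{itemize}
Both hold if $\Gamma_\mu=G$. Both are unchanged when the group is conjugated in $G$ or transposed. The elements $g'g^{-1}$ generate a conjugate of the group generated by the elements $g^{-1}g'$. Hence the conditions pass from the law of $g$ to the laws of $g^T$ and $g^{-1}$.

Put $m(g,P)=\min\{|gz|:z\in P,\ |z|=1\}$ and
$$
\Theta(g,P)=m(g,P)\,m((g^T)^{-1},P^\perp).
$$
Since $(g^T)^{-1}P^\perp=(gP)^\perp$, we have $\Theta(hg,P)\ge\Theta(h,gP)\Theta(g,P)$. If $Q_g$ is the span of the first $k$ right singular vectors of $g$, then
\begin{equation}\label{e.Theta}
\frac{\sigma_k(g)}{\sigma_{k+1}(g)}\,\langle P,Q_g\rangle^2\le\Theta(g,P)\le\frac{\sigma_k(g)}{\sigma_{k+1}(g)}.
\end{equation}
The upper bound is the min-max principle. For the lower bound, the orthogonal projections $P\to Q_g$ and $P^\perp\to Q_g^\perp$ are contractions whose determinants have modulus $|\langle P,Q_g\rangle|$, so they shrink no vector by more than that factor. In the symplectic case the two factors of $\Theta$ coincide, and $\Theta(g,P)=m(g,P)^2$.

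\begin{theorem}\label{t.GM}
Let $\mK$ be a weakly compact set of probability measures supported in a common compact subset of $G$, each satisfying {\rm(B1)} and {\rm(B2)}. There are $C,c>0$ with the following property. If $g_1,g_2,\dots$ are independent with laws in $\mK$, and $T_n=g_n\cdots g_1$, then
$$
\Prob\big(\Theta(T_n,P)\le e^{cn}\big)\le Ce^{-cn}\qquad\text{for all }n\in\N,\ P\in\mF.
$$
In particular, $\sigma_k(T_n)/\sigma_{k+1}(T_n)>e^{cn}$ with probability at least $1-Ce^{-cn}$.
\end{theorem}

If $\Gamma_\mu=\SL(d,\R)$ for all $\mu\in\mK$, this separates all the singular values, and so is a non-stationary form of the simplicity of the Lyapunov spectrum. Products whose laws form a stationary process were studied by Kifer \cite{Ki}; in Theorem~\ref{t.GM} the sequence of laws is arbitrary. The proof is given in Section~\ref{s.proof}.

We will apply the theorem to block Jacobi operators on $\ell^2(\Z;\C^W)=\ell^2(\Str)$,
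\begin{equation}\label{e.jacobi}
[H\psi](n)=A_n\psi(n+1)+A_{n-1}^T\psi(n-1)+V_n\psi(n).
\end{equation}
Here $A_n,V_n$ are real, $V_n$ is symmetric, and $A_n$, $A_n^{-1}$, $V_n$ are uniformly bounded. For \eqref{e.model}, $A_n=\mathrm{Id}$, and $V_n$ is the adjacency matrix of $\{1,\dots,W\}$ plus $\operatorname{diag}v(n,\cdot)$. For symmetric $S$ put
$$
u(S)=\begin{pmatrix}\mathrm{Id}&S\\0&\mathrm{Id}\end{pmatrix},\qquad
\bar u(S)=\begin{pmatrix}\mathrm{Id}&0\\S&\mathrm{Id}\end{pmatrix}.
$$
The transfer matrices are the symplectic matrices
$$
\Pi_n=u(E-V_n)\begin{pmatrix}0&-A_{n-1}^T\\A_{n-1}^{-1}&0\end{pmatrix},\qquad T_{a,b}=\Pi_b\cdots\Pi_{a+1}.
$$
With $\Psi(n)=(A_n\psi(n+1),\psi(n))$, every sequence $\psi$ satisfies
\begin{equation}\label{e.transfer}
\Psi(n)=\Pi_n\Psi(n-1)+\big([(H-E)\psi](n),\,0\big).
\end{equation}

\section{The Reduction to Independent Blocks}\label{s.red}

Fix $\ell\in\N$. The $j$-th \emph{block} of the operator \eqref{e.jacobi} is the string of pairs $(A_{n-1},V_n)$ with $j\ell<n\le(j+1)\ell$. Its transfer matrix is $T_{j\ell,(j+1)\ell}$. From now on, compact intervals have positive length.

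\begin{defi}
A weakly compact set $\mP$ of laws of a block, obeying common bounds on the coefficients, is \emph{admissible} on a compact interval $I$ if the following holds: for every law in $\mP$ and every $E\in I$, the law of the transfer matrix of the block satisfies (B1) and (B2), with $G=\Sp(2W,\R)$.
\end{defi}

The goal of this section is the following statement.

\begin{prop}\label{p.freeze}
In the setting of Theorem~\ref{t.main} or of Theorem~\ref{t.corr}{\rm(a)}, let $I$ be any compact interval. Then one can freeze some of the random variables so that, conditionally on their values, the blocks are independent and their laws lie in a fixed set $\mP$ that is admissible on $I$.

In the setting of Theorem~\ref{t.corr}{\rm(b)}, for $\phi$ outside a proper algebraic set, the same holds for all $I$ that avoid a finite set $\mathcal E=\mathcal E(\phi)$.
\end{prop}

We need two lemmas. The first one says that noise in two adjacent cross-sections is enough.

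\begin{lemma}\label{l.two}
Fix a law of a block and a point of its support. For $1\le p\le\ell$, let $\mathcal D_p$ be the linear span of those $S$ for which the point stays in the support when $V_p$ is replaced by $V_p+S$. Assume that for some $i$ both $\mathcal D_i$ and $\mathcal D_{i+1}$ contain positive definite matrices. Then for every $E\in\R$ the law $\mu$ of $T_{0,\ell}$ satisfies {\rm(B1)} and {\rm(B2)}.
\end{lemma}

\begin{proof}
Let $Z=T_{0,i}$ at the given point, and put $\Gamma=Z\Gamma_\mu Z^{-1}$. Adding $S$ to $V_i$ replaces $\Pi_i$ by $u(-S)\Pi_i$. Adding $S$ to $V_{i+1}$ replaces $\Pi_{i+1}$ by $\Pi_{i+1}\bar u((A_i^{-1})^TSA_i^{-1})$. If the new point is in the support, the corresponding unipotent factor lies in $\Gamma$. A polynomial that vanishes on an additive group of matrices vanishes on its real span. Hence there are positive definite $D,D'$ such that $u(tD)$ and $\bar u(tD')$ lie in $\Gamma$ for all $t\in\R$. Being one-parameter subgroups, they lie in the identity component.

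Since $m(\bar u(tD'),\R^W\oplus0)\to\infty$ as $t\to\infty$, condition (B2) holds.

For (B1), fix Lagrangian planes $P,Q$ and consider the polynomial
$$
p(s,t)=\langle P,\bar u(sD')u(tD)Q\rangle.
$$
It suffices to show that it is non-zero at one complex point. On $\C^W\oplus\C^W$ let $h(x,y)=\operatorname{Im}(y^*x)$. This form vanishes on the complexification of every real Lagrangian plane, in particular on $Q_\C$ and on $(P^\perp)_\C$. For a non-zero $(x,y)\in Q_\C$, put $x'=x+iDy$. Then
$$
h\big(\bar u(-iD')u(iD)(x,y)\big)=y^*Dy+x'^*D'x'>0.
$$
So $\bar u(-iD')u(iD)Q_\C$ meets $(P^\perp)_\C$ only at zero, which means that $p(-i,i)\ne0$.
\end{proof}

For block factors take $\ell=r+2$ and freeze all $\xi_n$ with $n\equiv1,\dots,r-1 \pmod\ell$. The block with sites $1,\dots,\ell$ then depends on the free letters $\xi_r,\xi_{r+1},\xi_{r+2}$, which influence no other block, and on a frozen string $w\in\mA^{2r-2}$. Let $\Gamma(w,\phi,E)$ be the group $\Gamma_\mu$ for its transfer matrix.

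\begin{lemma}\label{l.alg}
The set $\mathcal Z$ of pairs $(\phi,E)$ such that $\Gamma(w,\phi,E)\ne\Sp(2W,\R)$ for some $w$ is algebraic. There is $\phi$ with $(\phi,E)\notin\mathcal Z$ for all $E$.
\end{lemma}

\begin{proof}
The first claim is an instance of the known fact that Zariski density is an open condition; here is the argument. By Jordan's theorem, finite subgroups of $\mathrm{GL}(2W,\C)$ have abelian subgroups of bounded index, so their irreducible representations have bounded dimension. Choose $q$ such that $\dim\operatorname{Sym}^q\R^{2W}$ exceeds this bound.

We claim that an algebraic subgroup $\Gamma$ equals $\Sp(2W,\R)$ if and only if it spans the full matrix algebra both in the adjoint representation and in $\operatorname{Sym}^q\R^{2W}$. Necessity is Burnside's theorem, as both representations are absolutely irreducible. Conversely, the second representation shows that $\Gamma$ is infinite. Its Lie algebra is then a non-zero invariant subspace of the first representation, hence is everything.

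A group and its Zariski closure have the same linear span in these representations. So, for each $w$, failure of the criterion means the vanishing of a family of minors, formed from words in the finitely many generators $g^{-1}g'$. These minors are polynomials in $(\phi,E)$. There are finitely many $w$, so $\mathcal Z$ is algebraic.

For the second claim we use a computation of the kind made in \cite{GM}. Let $\phi$ depend only on its last argument and have two values that differ by $(1,2,\dots,W)$. Put $D=\operatorname{diag}(1,\dots,W)$. Now $V_1,V_2,V_3$ vary independently. As in Lemma~\ref{l.two} with $i=2$, a conjugate of $\Gamma(w,\phi,E)$ contains $u(tD)$, $\bar u(tD)$ and $\Pi_2u(tD)\Pi_2^{-1}$. With $B=E-V_2$, its Lie algebra $\mathfrak g$ therefore contains
$$
\begin{pmatrix}0&D\\0&0\end{pmatrix},\qquad
\begin{pmatrix}0&0\\D&0\end{pmatrix},\qquad
\begin{pmatrix}BD&-BDB\\D&-DB\end{pmatrix}.
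$$
Taking commutators of the first two, we may replace $D$ in them by any odd power of $D$, and hence by any diagonal matrix. So $\mathfrak g$ contains $\mathfrak{sl}(2,\R)^W$. As a module over this subalgebra, $\mathfrak{sp}(2W,\R)$ is the sum of the subalgebra itself and of pairwise inequivalent irreducible modules $\mathfrak m_{ij}$, $i<j$. Here $\mathfrak m_{ij}$ consists of the elements whose four blocks have only $(i,j)$ and $(j,i)$ entries. Since $B_{i,i+1}=-1$, the third matrix has a non-zero component in each $\mathfrak m_{i,i+1}$. Thus these modules lie in $\mathfrak g$. Finally, $[\mathfrak m_{ij},\mathfrak m_{jl}]=\mathfrak m_{il}$ for $i<j<l$, so $\mathfrak g=\mathfrak{sp}(2W,\R)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.freeze}]
For Theorem~\ref{t.main}, take $\ell=2$ and freeze nothing. Let $\mP$ consist of all products of $2W$ laws on $[-M,M]$ with variance at least $\varepsilon$. This set is compact. For each of its members, $\mathcal D_1$ and $\mathcal D_2$ consist of all diagonal matrices, so Lemma~\ref{l.two} applies.

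For a Gibbs field with interaction range $R$, take $\ell=R+2$. Freeze all cross-sections except the first two of each block. No term of the interaction involves free sites of two different blocks, so the blocks are conditionally independent. Since the interaction is bounded, every configuration of the two free cross-sections has conditional probability at least some fixed $\varepsilon'>0$. The laws with this property form a compact set, and Lemma~\ref{l.two} applies to each of them.

For block factors, the frozen model has finitely many laws of blocks. By Lemma~\ref{l.alg}, the codes $\phi$ with $\{\phi\}\times\R\subset\mathcal Z$ form a proper algebraic set. For any other code, $\mathcal E=\{E:(\phi,E)\in\mathcal Z\}$ is a proper algebraic subset of $\R$, hence finite.
\end{proof}

\section{The Proof of the Matrix Theorem}\label{s.proof}

Let $\tau$ be the shift on the compact space $\mK^\N$. A sequence $\bmu=(\mu_1,\mu_2,\dots)$ is \emph{recurrent} if $\tau^{n_j}\bmu\to\bmu$ for some $n_j\to\infty$. Theorem~\ref{t.GM} reduces to a qualitative statement:

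\begin{prop}\label{p.main}
If the sequence of laws of $g_1,g_2,\dots$ is recurrent, then for every $P\in\mF$ we have $\Theta(T_n,P)\to\infty$ almost surely.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t.GM} assuming Proposition~\ref{p.main}]
The function $\varphi_n(\bmu,P)=\E\log\Theta(T_n,P)$ is continuous on $\mK^\N\times\mF$, and $|\log\Theta(T_n,P)|\le Cn$. We claim that $\min\varphi_n>0$ for some $n$.

Otherwise, choose points $z_n$ with $\varphi_n(z_n)\le0$. Consider the Markov chain $Z_j$ that moves from $(\bmu,P)$ to $(\tau\bmu,gP)$, where $g$ has law $\mu_1$. Start it at $z_n$ and average the laws of $Z_0,\dots,Z_{n-1}$. The transition operator preserves continuity, so any limit point $\lambda$ of these averages is stationary. Fix $q$, cut $[0,n)$ into intervals of length $q$ in each of the $q$ possible ways, and use supermultiplicativity. This gives
$$
0\ge\varphi_n(z_n)\ge\frac1q\sum_{j<n}\E\varphi_q(Z_j)-O(q).
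$$
Dividing by $n$, we get $\int\varphi_q\,d\lambda\le0$ for every $q$.

Now start the chain from $\lambda$, with $Z_0=(\bmu,P)$. Then $f_n=\log\Theta(T_n,P)$ is a superadditive cocycle over a stationary process. By Kingman's theorem, $f_n/n$ converges almost surely and in $L^1$ to a limit $f$ with $\E f\le0$.

On the other hand, the law of $\bmu$ is $\tau$-invariant, so $\bmu$ is almost surely recurrent by Poincar\'e's theorem. Proposition~\ref{p.main} gives $f_n\to\infty$ almost surely. As in Kesten's lemma \cite{Ke}, this forces linear growth. Indeed, the events $Y_N=\{f_n\ge1\text{ for all }n\ge N\}$ cover almost everything. Almost every point of $Y_N$ returns to $Y_N$ with some positive frequency $\rho$. Choose greedily return times $0=t_0<t_1<\cdots$ with gaps at least $N$. Then $f_{t_i}\ge i$ and $t_i\le(N/\rho+o(1))i$. So $f>0$ almost surely, a contradiction.

Thus $\min\varphi_q>0$ for some $q$. Since $\log\Theta(T_q,P)$ is bounded, there are $s>0$ and $\theta<1$ such that $\E\,\Theta(T_q,P)^{-s}\le\theta$ for all $\bmu$ and $P$. By independence and supermultiplicativity, $\E\,\Theta(T_n,P)^{-s}\le C\theta^{n/q}$. Chebyshev's inequality completes the proof.
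\end{proof}

It remains to prove Proposition~\ref{p.main}. We use the martingale of Furstenberg \cite{F} and Guivarc'h--Raugi \cite{GR}, and the minimal rank argument of Goldsheid--Margulis \cite{GM}; see \cite{BL} for the classical theory. Stationarity will be replaced by the monotonicity of two integer-valued quantities.

It is convenient to transpose. For the rest of this section, $\mK$ denotes the family of transposed measures, $h_n=g_n^T$ has law $\mu_n$, and $X_n=T_n^T=h_1\cdots h_n$. The sets of \emph{words} of $\bmu$ are
$$
S(a,b)=\supp\mu_{a+1}\cdots\supp\mu_b,\qquad S(a,a)=\{\mathrm{Id}\}.
$$
If $\bmu^j\to\bmu$, then every word in $S(a,b)$ for $\bmu$ is a limit of words in $S(a,b)$ for $\bmu^j$.

Let $\mS$ be the closure of $\{tg:t\ge0,\ g\in G\}$ in $\End\mV$. It is closed under products and transposition, and its elements send vectors of $\mF$ to multiples of such vectors. Call a subspace of $\mV$ \emph{small} if it is orthogonal to some $P\in\mF$. This class is closed and $G$-invariant.

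Order the basis $e_1,\dots,e_d$ so that the Cartan decomposition of $G$ has decreasing diagonal entries. In the symplectic case, $e_{d+1-i}$ is then conjugate to $e_i$. Passing to the limit in this decomposition, we can write every non-zero $\Phi\in\mS$ as
\begin{equation}\label{e.cartan}
\Phi=\|\Phi\|\,\kappa\, b\,\kappa',\qquad \kappa,\kappa'\in G\cap \mathrm O(d),
\end{equation}
where $b$ is diagonal in the standard basis of $\mV$ and fixes $e_1\wedge\dots\wedge e_k$. Consequently, the kernel of $\Phi$ is small, and its image contains an element of $\mF$. If $\Phi$ has rank one, it is a multiple of $\langle P,\cdot\rangle Q$ with $P,Q\in\mF$.

\begin{lemma}\label{l.span}
Let $G$ act linearly and polynomially, on the right, on a space of dimension $N$, and let $z$ be a non-zero vector. For every $\bmu\in\mK^\N$ there is $1\le n\le N$ such that the span of $z\cdot S(0,n)$ is invariant under $\Gamma_{\mu_n}$.
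\end{lemma}

\begin{proof}
Denote the span by $B_n$. For $g\in\supp\mu_n$ we have $B_{n-1}\cdot g\subset B_n$. Thus $\dim B_n$ is non-decreasing, and $\dim B_n=\dim B_{n-1}$ for some $1\le n\le N$. For this $n$, $B_{n-1}\cdot g=B_n$ for all $g\in\supp\mu_n$. So every $g^{-1}g'$ preserves $B_n$. The stabilizer of a subspace is an algebraic group, hence contains $\Gamma_{\mu_n}$.
\end{proof}

\begin{lemma}\label{l.steer}
Let $N=\dim\End\mV$. For every $\bmu\in\mK^\N$, every non-zero $\Phi\in\mS$ and every $Q\in\mF$, there is $g\in S(0,N)$ with $\Phi gQ\ne0$.
\end{lemma}

\begin{proof}
Take $n$ from Lemma~\ref{l.span} with $z=\Phi$, and fix $g'\in S(0,n)$ and $g''\in S(n,N)$. The kernel of $\Phi g'$ is small, so by (B1) there is $\gamma\in\Gamma_{\mu_n}$ with $\Phi g'\gamma g''Q\ne0$. But $\Phi g'\gamma$ is a linear combination of operators $\Phi g$ with $g\in S(0,n)$. One of these satisfies $\Phi gg''Q\ne0$.
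\end{proof}

Now let $\bmu$ be recurrent. For $n\ge0$, let $\Sigma_n\subset\mS$ be the set of all limits of sequences $t_jw_j$ such that
$$
t_j\ge0,\qquad w_j\in S(n,n_j),\qquad n_j\to\infty,\qquad \tau^{n_j}\bmu\to\bmu.
$$
These sets are closed cones, and $S(0,n)\Sigma_n\subset\Sigma_0$.

Moreover, $\Sigma_0$ is a semigroup. Indeed, let $\Phi=\lim t_jw_j$ and $\Phi'=\lim t_i'w_i'$, with lengths $n_j$ and $n_i'$. For fixed $i$ and large $j$, the word $w_i'$ is close to a word in $S(n_j,n_j+n_i')$, and $\tau^{n_j+n_i'}\bmu$ is close to $\tau^{n_i'}\bmu$. A diagonal argument gives $\Phi\Phi'\in\Sigma_0$.

\begin{lemma}\label{l.rank}
Let $\bmu$ be recurrent.
\begin{enumerate}[{\rm(a)}]
\item For all $n\ge0$, non-zero $\Phi\in\mS$ and $Q\in\mF$, there is $\Psi\in\Sigma_n$ with $\Phi\Psi Q\ne0$.
\item $\Sigma_0$ contains an operator of rank one.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\tau^{n_j}\bmu\to\bmu$, and let $N$ be as in Lemma~\ref{l.steer}. Along a subsequence, $\tau^{n_j-N}\bmu$ converges to some $\bmu'$, and some normalized words from $S(n+N,n_j-N)$ converge to an operator $\Psi'\ne0$. Lemma~\ref{l.steer} gives a word $w'$ of length $N$ for $\bmu'$ with $\Psi'w'Q\ne0$. It then gives $w\in S(n,n+N)$ with $\Phi w\Psi'w'Q\ne0$. Take $\Psi=w\Psi'w'\in\Sigma_n$.

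(b) Let $\pi\in\Sigma_0$ have the least positive rank, and let $U$ be its image. The closure of $\{\pi\Psi|_U:\Psi\in\Sigma_0\}$ is a cone and a semigroup in $\End U$. If $B$ belongs to it, then $B\pi\in\Sigma_0$, so $B$ is either zero or invertible. Its elements of norm one therefore form a compact set of invertible maps. Its elements of determinant $\pm1$ thus form a compact subsemigroup of $\mathrm{GL}(U)$, unless there are none. Such a semigroup is a compact group, and so preserves a Euclidean norm $|\cdot|_U$. We conclude that
\begin{equation}\label{e.conf}
\text{for every }\Psi\in\Sigma_0,\text{ the form }|\pi\Psi x|_U^2\text{ on }U\text{ is a multiple of }|x|_U^2.
\end{equation}

Apply Lemma~\ref{l.span} to the quadratic form $z(x)=|\pi x|_U^2$ on $\mV$, with $G$ acting by composition. We obtain $n$ such that the span $\mathcal B$ of the forms $z\circ g$, $g\in S(0,n)$, is invariant under $\Gamma=\Gamma_{\mu_n}$. Choose $Q\in\mF$ lying in $U$, and use (a) to find $\Psi\in\Sigma_n$ with $\Psi Q\ne0$. Since $S(0,n)\Psi\subset\Sigma_0$, property \eqref{e.conf} shows that every form in $\mathcal B$, composed with $\Psi|_U$, is a multiple of $|\cdot|_U^2$.

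By (B2), positive multiples of elements of $\Gamma$ converge in $\End\mV$ to an operator $\omega=\langle P_0,\cdot\rangle Q_0$ with $P_0,Q_0\in\mF$. Fix $g\in S(0,n)$. By (B1), there are $\gamma,\gamma'\in\Gamma$ with $\pi g\gamma Q_0\ne0$ and $\langle P_0,\gamma'\Psi Q\rangle\ne0$. The space $\mathcal B$ is closed and $\Gamma$-invariant, so it contains $z\circ(g\gamma\omega\gamma')$. Hence the form
$$
x\mapsto|\pi g\gamma\omega\gamma'\Psi x|_U^2,\qquad x\in U,
$$
is a multiple of $|x|_U^2$. It has rank at most one, and it does not vanish at $Q$. Therefore $\dim U=1$.
\end{proof}

Next we need a substitute for a stationary measure. Let $\mathcal H$ be the set of pairs $(\bmu,\bnu)$, where $\bmu\in\mK^\N$ and $\bnu=(\nu_0,\nu_1,\dots)$ is a sequence of probability measures on $\mF$ with
$$
\nu_{n-1}=\mu_n*\nu_n\qquad\text{for all }n\ge1.
$$
This set is compact and shift-invariant. Every $\bmu$ occurs in it: solve the equations backwards from time $N$, and take a limit point as $N\to\infty$. Let $\mathcal N$ be the compact set of all measures $\nu_0$ that occur in $\mathcal H$. For a subspace $Y\subset\mV$, we write $\nu(Y)$ for $\nu(\mF\cap Y)$.

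\begin{lemma}\label{l.null}
If $\nu\in\mathcal N$ and $Y$ is small, then $\nu(Y)=0$.
\end{lemma}

\begin{proof}
Suppose not. Let $p$ be the least dimension of a small subspace charged by a measure in $\mathcal N$. By compactness and upper semicontinuity, $\nu(Y)$ attains a maximum $\alpha>0$ over $\nu\in\mathcal N$ and small $Y$ of dimension $p$. Take $(\bmu,\bnu)\in\mathcal H$ such that $\nu_0$ attains this maximum. Let $\mathcal Y_n$ be the set of small subspaces $Y$ of dimension $p$ with $\nu_n(Y)=\alpha$. Two different members intersect in a $\nu_n$-null set, so $\#\mathcal Y_n\le1/\alpha$.

If $Y\in\mathcal Y_{n-1}$, then $\alpha=\int\nu_n(g^{-1}Y)\,d\mu_n(g)$. Hence $g^{-1}Y\in\mathcal Y_n$ for almost every $g$. As $\mathcal Y_n$ is finite, this holds for every $g\in\supp\mu_n$. Thus $\#\mathcal Y_n$ is positive, non-decreasing and bounded. For large $n$ we get $g^{-1}\mathcal Y_{n-1}=\mathcal Y_n$ for all $g\in\supp\mu_n$.

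It follows that $\Gamma_{\mu_n}$ permutes the finite set $\mathcal Y_n$, and that $\Gamma_{\mu_n}^0$ preserves each of its members. Such a member contains some $Q\in\mF$ and is orthogonal to some $P\in\mF$. This contradicts (B1).
\end{proof}

In particular, for non-zero $\Phi\in\mS$ and $\nu\in\mathcal N$, the image $\Phi\nu$ under the projective action of $\Phi$ is a well-defined probability measure on $\mF$. It depends continuously on $(\Phi,\nu)$, because the action is jointly continuous off the $\nu$-null set $\ker\Phi$.

\begin{proof}[Proof of Proposition~\ref{p.main}]
Choose $\bnu$ with $(\bmu,\bnu)\in\mathcal H$. The measures $M_n=X_n\nu_n$ form a martingale. They converge almost surely to a random measure $M_\infty$ with $\E M_\infty=\nu_0$.

\emph{Step 1: $M_\infty$ is almost surely a Dirac measure.} For a continuous real function $f$ on $\mF$ and $q\ge1$, put
$$
I_n=\int\big|(X_ng\nu_{n+q})(f)-M_n(f)\big|^2\,d(\mu_{n+1}*\dots*\mu_{n+q})(g).
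$$
Orthogonality of martingale increments gives
$$
\sum_n\E I_n=\sum_n\E|M_{n+q}(f)-M_n(f)|^2\le q\|f\|_\infty^2.
$$
So, almost surely, $I_n\to0$ for all $q$ and all $f$ in a countable dense set. Fix such a realization.

Choose $n_j\to\infty$ such that $\tau^{n_j}(\bmu,\bnu)\to(\bmu,\bnu')\in\mathcal H$ and $X_{n_j}/\|X_{n_j}\|\to\Phi$ in $\End\mV$. Passing to the limit in $I_{n_j}$ and using continuity in $g$, we obtain
\begin{equation}\label{e.inv}
\Phi g\nu_q'=M_\infty\qquad\text{for all }q\ge1,\ g\in S(0,q).
\end{equation}
By Lemma~\ref{l.rank}, there are $\pi\in\Sigma_0$ of rank one and $\Psi\in\Sigma_0$ with $\Phi\Psi\pi\ne0$. The operator $\Psi\pi$ is a limit of multiples of words from the sets $S(0,q)$. Passing to the limit in \eqref{e.inv} along a subsequence gives $M_\infty=\Phi\Psi\pi\nu''$ for some $\nu''\in\mathcal N$. Since $\Phi\Psi\pi$ has rank one, $M_\infty=\delta_{Q_\infty}$ for some $Q_\infty\in\mF$. The law of $Q_\infty$ is $\nu_0$.

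\emph{Step 2: the singular values separate.} Consider any subsequence along which $X_n/\|X_n\|\to\Phi$, $\nu_n\to\nu'$, the factors in the Cartan decomposition converge as in \eqref{e.cartan}, and $\sigma_{k+1}(X_n)/\sigma_k(X_n)\to\theta$. Then $\Phi\nu'=\delta_{Q_\infty}$.

Suppose that $\theta>0$. Then $\Phi^T$ is injective on the two-dimensional space
$$
\big\{\kappa\big(e_1\wedge\dots\wedge e_{k-1}\wedge(se_k+te_{k+1})\big):s,t\in\R\big\},
$$
all of whose unit vectors belong to $\mF$. One of them, say $P'$, is orthogonal to $Q_\infty$. So $\langle\Phi^TP',Q\rangle=0$ for $\nu'$-almost every $Q$. As $\Phi^TP'$ is a non-zero multiple of an element of $\mF$, this contradicts Lemma~\ref{l.null}.

Hence $\theta=0$, the operator $\Phi$ has rank one, and $\kappa(e_1\wedge\dots\wedge e_k)=\pm Q_\infty$. Since $T_n=X_n^T$, we have shown that $\sigma_k(T_n)/\sigma_{k+1}(T_n)\to\infty$ and $Q_{T_n}\to Q_\infty$. By Lemma~\ref{l.null}, $\langle P,Q_\infty\rangle\ne0$ almost surely. The proposition now follows from \eqref{e.Theta}.
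\end{proof}

\section{Proof of Localization}\label{s.loc}

We now turn Theorem~\ref{t.GM} into a spectral statement.

\begin{prop}\label{p.loc}
Assume that the blocks of the operator \eqref{e.jacobi} are independent, with laws in a set $\mP$ that is admissible on $I$. Then there are $C,c>0$, depending only on $\mP$ and $I$, such that for all $x,y\in\Str$,
\begin{equation}\label{e.dlI}
\E\sup_{|f|\le1}|\langle\delta_x,f(H)\chi_I(H)\delta_y\rangle|\le Ce^{-c|x-y|}.
\end{equation}
\end{prop}

\subsection{Estimates at a Fixed Energy}

The laws of the transfer matrices of blocks, for all laws in $\mP$ and all $E\in I$, form a compact family to which Theorem~\ref{t.GM} applies. The same is true for the inverse matrices. We obtain $C,c>0$ such that for all $i<j$ and $E\in I$,
\begin{equation}\label{e.exp}
\begin{aligned}
\Prob\big(m(T_{i,j},P^-)<e^{c(j-i)}\big)&\le Ce^{-c(j-i)},\\
\Prob\big(m(T_{i,j}^{-1},P^+)<e^{c(j-i)}\big)&\le Ce^{-c(j-i)}.
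\end{aligned}
\end{equation}
Here $P^-$ is any Lagrangian plane determined by the pairs $(A_{n-1},V_n)$ with $n\le i$, and $P^+$ is any one determined by the pairs with $n>j$. To get the first bound, condition on everything to the left of the complete blocks contained in $(i,j]$. The incomplete blocks at the two ends contribute only bounded factors. The second bound is symmetric.

Fix $K\ge c$ such that $\|\Pi_n^{\pm1}\|\le e^K$ for all $E\in I$. For an interval $\Lambda\subset\Z$, let $H_\Lambda$ be the restriction of $H$ to $\ell^2(\Lambda;\C^W)$. Let $G_\Lambda(j,n;E)$ denote the $W\times W$ blocks of $(H_\Lambda-E)^{-1}$.

\begin{lemma}\label{l.green}
Let $E\in I$, and let $q$ be an integer with $1\le q\le|\Lambda|/2$. With probability at least $1-C|\Lambda|^2e^{-cq}$, we have $E\notin\sigma(H_\Lambda)$ and
$$
\|G_\Lambda(j,n;E)\|\le2e^{3Kq-c|j-n|}\qquad\text{for all }j,n\in\Lambda.
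$$
\end{lemma}

\begin{proof}
We may assume that $e^{cq}\ge4$. Write $\Lambda=(a,b]$, and consider the Lagrangian planes defined by the two boundary conditions:
$$
P_n^-=T_{a,n}(\R^W\oplus0),\qquad P_n^+=T_{n,b}^{-1}(0\oplus\R^W).
$$
By \eqref{e.exp}, with the stated probability the following holds whenever $a\le i<j\le b$ and $j-i\ge q$. The matrix $T_{i,j}$ expands every vector of $P_i^-$ by at least $e^{c(j-i)}$, and $T_{i,j}^{-1}$ does the same on $P_j^+$. We work on this event, and claim that for $n\in\Lambda$,
\begin{equation}\label{e.angle}
|z|\le2e^{Kq}|z-w|\qquad\text{for all }z\in P_n^-,\ w\in P_n^+.
\end{equation}
We may assume that $|z|=1$ and $|z-w|\le\frac12$. If $n+q\le b$, let $T=T_{n,n+q}$; then $|Tz|\ge4$ and $|Tw|\le\frac12$. Otherwise $n-q\ge a$, and we let $T=T_{n-q,n}^{-1}$; then $|Tw|\ge2$ and $|Tz|\le\frac14$. In both cases $|T(z-w)|\ge1$, and \eqref{e.angle} follows.

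In particular, $P_n^-\cap P_n^+=\{0\}$, so $E\notin\sigma(H_\Lambda)$. Let $\zeta\in\R^W$ be a unit vector, and let $\psi=G_\Lambda(\cdot,n;E)\zeta$, extended by zero. By \eqref{e.transfer}, the vectors $z=\Pi_n\Psi(n-1)\in P_n^-$ and $w=\Psi(n)\in P_n^+$ differ by $(\zeta,0)$. Hence $|z|\le2e^{Kq}$.

For $a<j\le n$, the value $\psi(j)$ is the second component of $T_{j,n}^{-1}z\in P_j^-$. This vector has norm at most $e^{-c(n-j)}|z|$ if $n-j\ge q$, and at most $e^{Kq}|z|$ otherwise. This proves the bound for $j\le n$. The case $j>n$ follows by symmetry of the Green function.
\end{proof}

\subsection{Proof of Dynamical Localization}

To pass from one energy to all energies, we use an argument in the spirit of \cite{ETV}. It leads to a two-box estimate of the type familiar from multi-scale analysis.

\begin{proof}[Proof of Proposition~\ref{p.loc}]
Let $x$ and $y$ lie in the cross-sections $n$ and $n'$, and put $L=\lfloor|n-n'|/3\rfloor$. We may assume that $L$ is large. Let $\Lambda=[n-L,n+L]$ and $\Lambda'=[n'-L,n'+L]$. No block meets both intervals, so $H_\Lambda$ and $H_{\Lambda'}$ are independent. Put
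$$
F(E)=\|G_\Lambda(n-L,n;E)\|+\|G_\Lambda(n+L,n;E)\|,
$$
with $F=\infty$ on $\sigma(H_\Lambda)$.

Lemma~\ref{l.green} with $q=\lfloor cL/(6K)\rfloor$ gives $\beta\in(0,c]$ such that
\begin{equation}\label{e.decay}
\Prob\big(F(E)>e^{-\beta L}\big)\le Ce^{-\beta L},\qquad E\in I.
\end{equation}
Let $\eta=e^{-\beta L/8}$. The same lemma with $q=\lfloor\beta L/(48K)\rfloor$ bounds the norm of the resolvent by $2|\Lambda|e^{\beta L/16}<1/(2\eta)$. This is a Wegner estimate: for some $\beta'>0$,
\begin{equation}\label{e.wegner}
\Prob\big(\dist(E,\sigma(H_\Lambda))\le2\eta\big)\le Ce^{-\beta'L},\qquad E\in I.
\end{equation}

Let $J=\{E\in I:\dist(E,\sigma(H_\Lambda))\ge\eta\}$, and define $J'$ in the same way from $\Lambda'$. Suppose that some $E\in I$ lies in neither set. Then there is an eigenvalue of $H_{\Lambda'}$ whose nearest point in $I$ is within $2\eta$ of $\sigma(H_\Lambda)$. There are at most $W|\Lambda'|$ such nearest points. Conditioning on $H_{\Lambda'}$ and using \eqref{e.wegner}, we get
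\begin{equation}\label{e.cover}
\Prob(J\cup J'\ne I)\le CLe^{-\beta'L}.
\end{equation}

By \eqref{e.decay}, Fubini's theorem and Markov's inequality, with probability at least $1-Ce^{-\beta L/2}$ the set $\{E\in I:F(E)>e^{-\beta L}\}$ has measure at most $e^{-\beta L/2}$. On this event, every $E\in J$ is within $2e^{-\beta L/2}$ of some $E'\in I$ with $F(E')\le e^{-\beta L}$. The resolvents at $E$ and $E'$ have norms at most $1/\eta$ and $2/\eta$. The resolvent identity then yields
\begin{equation}\label{e.supF}
\sup_{E\in J}F(E)\le9e^{-\beta L/4}.
\end{equation}

For a site $z\in\hat\Lambda=\Lambda\times\{1,\dots,W\}$, define the bounded Borel function
$$
a_z(E)=\chi_J(E)\,\langle\delta_z,(H_\Lambda-E)^{-1}\delta_x\rangle.
$$
For $w\in\hat\Lambda$ we have $\sum_zH(w,z)a_z(E)=Ea_w(E)+\delta_{w,x}\chi_J(E)$. Apply $a_z(H)$ to the identity $H\delta_z=\sum_wH(w,z)\delta_w$, and sum over $z\in\hat\Lambda$. The terms $a_z(H)H\delta_z$ cancel, and we are left with
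$$
\chi_J(H)\delta_x=-\sum_{z\in\hat\Lambda,\ w\notin\hat\Lambda}H(w,z)\,a_z(H)\delta_w.
$$
Only sites $z$ in the two boundary cross-sections contribute. So \eqref{e.supF} implies $\|\chi_J(H)\delta_x\|\le Ce^{-\beta L/4}$. The same bound holds for $\chi_{J'}(H)\delta_y$, with the same probability.

If $J\cup J'=I$, then for every $f$ with $|f|\le1$,
$$
|\langle\delta_x,f(H)\chi_I(H)\delta_y\rangle|\le\|\chi_J(H)\delta_x\|+\|\chi_{J'}(H)\delta_y\|.
$$
The left-hand side never exceeds $1$. Together with \eqref{e.cover}, this proves \eqref{e.dlI}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dynloc} and of the dynamical part of Theorem~\ref{t.corr}]
By Proposition~\ref{p.freeze}, we can apply Proposition~\ref{p.loc} conditionally on the frozen variables. The constants do not depend on the frozen values, so \eqref{e.dlI} also holds after integrating over them. In Theorems~\ref{t.dynloc} and~\ref{t.corr}(a), take for $I$ an interval that contains the spectrum of every realization.
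\end{proof}

\subsection{Proof of Spectral Localization}

\begin{proof}[Proof of Theorem~\ref{t.main} and of the spectral part of Theorem~\ref{t.corr}]
Assume that \eqref{e.dlI} holds on $I$. Then, almost surely, for every $y\in\Str$,
$$
\sum_{x\in\Str}e^{c|x|/2}\sup_{|f|\le1}|\langle\delta_x,f(H)\chi_I(H)\delta_y\rangle|<\infty.
$$
Taking $f(E)=e^{-itE}$, we see that the orbit of $\chi_I(H)\delta_y$ under the unitary group is precompact. By the RAGE theorem, the spectrum in $I$ is pure point. Taking $f=\chi_{\{E\}}$ with $E\in I$, we see that every vector $\chi_{\{E\}}(H)\delta_y$ decays exponentially. These vectors span the eigenspace, whose dimension is at most $2W$. So all eigenfunctions with eigenvalues in $I$ decay exponentially. This proves Theorems~\ref{t.main} and~\ref{t.corr}(a).

In Theorem~\ref{t.corr}(b), cover $\R\setminus\mathcal E$ by countably many compact intervals. The operator is ergodic, so for fixed $E$ the rank of $\chi_{\{E\}}(H)$ is almost surely zero or infinite. As this rank is at most $2W$, the finite set $\mathcal E$ almost surely carries no spectral weight.
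\end{proof}

\section{Degenerate Noise: Examples}\label{s.ex}

We close with three elementary examples that explain the form of the assumptions.

\begin{prop}
\
\begin{enumerate}[{\rm(a)}]
\item On the strip of width $3$, there are non-constant block codes for which $H$ has absolutely continuous spectrum. The same example shows that in Theorem~\ref{t.main} it is not enough for one row to be random.
\item In Lemma~\ref{l.two}, one random cross-section per block is not enough.
\item Theorem~\ref{t.GM} fails if $\Gamma_\mu$ is replaced by the algebraic group generated by $\supp\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $v(n,1)=v(n,3)=0$, and let $v(n,2)$ be arbitrary. The functions of the form $\psi(n,\cdot)=\varphi(n)(1,0,-1)$ form an invariant subspace. On it, $H$ acts as the free operator on $\Z$.

(b) Let $W=1$ and $\ell=2$, with the potential random at odd sites and zero at even sites. The sequence $\psi(2j)=(-1)^j$, $\psi(2j+1)=0$ solves $H\psi=0$ for every realization. So at $E=0$ all transfer matrices of blocks preserve one line, and (B1) fails.

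(c) Let $h\in\SL(d,\R)$ be a non-scalar diagonal matrix with positive entries. Let $g_n$ be uniformly distributed on $h\,\mathrm{SO}(d)$ for odd $n$, and on $\mathrm{SO}(d)\,h^{-1}$ for even $n$. Each of these two sets generates a Zariski dense subgroup, because $\mathfrak{so}(d)$ is a maximal subalgebra of $\mathfrak{sl}(d,\R)$ and is not normalized by $h$. Nevertheless, $T_{2n}\in\mathrm{SO}(d)$ for all $n$.
\end{proof}

\end{document}
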